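\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{open}{Open Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bI}{\mathbf I}
\newcommand{\env}{\overline{\mathbf P}}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Logarithmic corrections and the scaling limit\\ of self-avoiding walk in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the number of $n$-step self-avoiding walks on $\Z^4$ with sufficiently spread-out steps is asymptotic to $a\mu^n(\log n)^{1/4}$, that their mean-square displacement is asymptotic to $Dn(\log n)^{1/4}$, and that their scaling limit is Brownian motion. The same holds for the nearest-neighbor weakly self-avoiding walk at small coupling, in discrete and in continuous time. The proof iterates over all scales a comparison between the intersection graph of time blocks and sparse long range percolation.
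\end{abstract}

\section{Introduction}

A polymer in a good solvent cannot pass through itself, and self-avoiding walk is the standard lattice model of this constraint \cite{dG,MS}. The constraint is expected to change the size exponent of the chain below four dimensions and to leave it unchanged above. In dimension four, renormalization group calculations predict that it survives in the form of powers of a logarithm \cite{BLZ,Dup}.

We consider three models, each given by a random walk $S$ on $\Z^4$ with $S_0=0$ and a parameter $\beta\in(0,\infty]$.
\begin{itemize}
\item[(a)] \emph{Spread-out self-avoiding walk.} The steps are uniform on $\{x:0<\|x\|_\infty\le L\}$, and $\beta=\infty$.
\item[(b)] \emph{Weakly self-avoiding walk.} $S$ is simple random walk, and $\beta<\infty$.
\item[(c)] \emph{Continuous-time weakly self-avoiding walk.} $S$ is simple random walk with jump rate one, and $\beta<\infty$.
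\end{itemize}
Let $I_n=\sum_{0\le i<j\le n}\1\{S_i=S_j\}$. In model (c), $n$ is real and the sum is an integral. With the convention $\infty\cdot0=0$, set
\[
 c_n=\mathbb E[e^{-\beta I_n}],\qquad
 d\mathsf P_n=c_n^{-1}e^{-\beta I_n}\,d\mathbb P,\qquad
 v_n=\mathsf E_n|S_n|^2 .
\]
In model (a), $\mathsf P_n$ is uniform on the $n$-step self-avoiding walks, and their number is $((2L+1)^4-1)^nc_n$.

In dimensions five and higher, diffusive behavior was proved with the lace expansion by Brydges and Spencer \cite{BS} and by Hara and Slade \cite{HS}. In dimension four, rigorous work has relied on field theory. Iagolnitzer and Magnen \cite{IM} analyzed the Green function of a related continuum model, and Brydges and Imbrie \cite{BI} obtained the end-to-end distance on a hierarchical lattice. For model (c) with small $\beta$, Bauerschmidt, Brydges and Slade found the decay of the critical two-point function \cite{BBS2} and the logarithmic correction to the susceptibility \cite{BBS1}. Bauerschmidt, Slade, Tomberg and Wallace \cite{BSTW} then treated correlation lengths of finite order.

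These theorems on $\Z^4$ concern Laplace transforms in $n$, so they determine $c_n$ and $v_n$ only in an averaged sense. The asymptotics at fixed length and the convergence to Brownian motion are stated as conjectures in \cite[Section~1]{BBS1}. For a strictly self-avoiding walk on $\Z^4$, we know of no earlier proof of the logarithmic corrections, even in averaged form. Our first theorem settles these questions for the three models above.

\begin{thm}\label{thm:main}
There exist $L_0<\infty$ and $\beta_0,\kappa>0$ such that the following holds in model (a) with $L\ge L_0$, and in models (b) and (c) with $0<\beta\le\beta_0$. There are constants $a,\mu,D\in(0,\infty)$, depending on the model, such that
\begin{align*}
 c_n&=a\,\mu^n(\log n)^{1/4}\bigl\{1+O((\log n)^{-\kappa})\bigr\},\\
 v_n&=D\,n(\log n)^{1/4}\bigl\{1+O((\log n)^{-\kappa})\bigr\}.
\end{align*}
Moreover, under $\mathsf P_n$ the process $(2v_n^{-1/2}S_{ns})_{0\le s\le1}$ converges in distribution to standard Brownian motion in $\mathbb R^4$.
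\end{thm}

\begin{rem}
A small parameter is needed to start an induction on scales. The nearest-neighbor strictly self-avoiding walk is therefore not covered.
\end{rem}

Both corrections are driven by the chance that two independent polymers meet. Let $S,S'$ be independent with law $\mathsf P_n$, let $I_n(z)=\sum_{0\le i,j\le n}\1\{S_i=z+S'_j\}$, again an integral in model (c), and put
\[
 w_n=\sum_{z\in\Z^4}\mathsf E_n\otimes\mathsf E_n\bigl[1-e^{-\beta I_n(z)}\bigr].
\]
In model (a) this is the expected number of translates of $S'$ that intersect $S$. Our second theorem gives its asymptotics, with a constant that does not depend on the model.

\begin{thm}\label{thm:two}
Under the assumptions of Theorem~\ref{thm:main},
\[
 \frac{w_n}{v_n^2}=\frac{\pi^2}{16\log n}\bigl\{1+O((\log n)^{-\kappa})\bigr\}.
\]
\end{thm}

Our starting point is an idea of Adhikari, Okada and Shiraishi \cite{AOS}, who studied the graph distance on the trace of simple random walk. They cut the path into time blocks and join two blocks when they intersect. If there are at most of order $\log n$ blocks, this graph is sparse and overlapping edges are negligible. It then behaves like long range percolation, in which an edge of length $\ell$ has probability about $g\ell^{-2}$ with $g$ of order $1/\log n$.

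A self-avoiding walk is a walk conditioned to have no such edge, and this explains the exponents heuristically. With $M$ blocks, the expected number of long edges is $\mathrm{const}\cdot M-g\log M+O(g)$. Forbidding them therefore multiplies $c_n$ by $M^g$, apart from an exponential factor. An edge of length $\ell$ closes a loop and cancels the variance of $\ell$ blocks, so forbidding edges also multiplies $v_n$ by $M^g$. For two walks, configurations with two edges between them reduce $w_n$ by the factor $M^{-2g}$. Since $g$ is proportional to $w_n/v_n^2$, we expect
\[
 \frac{dg}{d\log n}=-4g^2,\qquad\text{so that}\qquad g\sim\frac1{4\log n}.
\]

The main obstacle is that the blocks of a self-avoiding walk are far from independent. Indeed, Theorem~\ref{thm:main} shows that $c_{2t}/c_t^2\to0$. We keep the interaction between consecutive blocks in the reference measure, which makes the blocks a Markov chain. This chain cannot be expected to mix uniformly, because a block may trap its continuation. We therefore measure errors against an \emph{envelope} $H$ that dominates the eigenfunction $h$ of the transfer operator. The envelope at the next scale is $h+\vartheta H$, with $\vartheta$ small. Since the interaction is repulsive, upper bounds in terms of the envelope pass from one scale to the next, and the constants do not grow. At each scale, inclusion--exclusion with at most three edges is then enough.

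Several ingredients have earlier sources. The block graph and the treatment of overlapping edges follow \cite{AOS}. The truncation in Lemma~\ref{lem:overlap} plays the role of the freezing lemma used there, which goes back to Lawler \cite{Law92}. Comparing lengths $n$ and $2n$ to obtain sharp logarithmic asymptotics is in the spirit of \cite{Law95,SW}. Renormalization along the chain appears non-rigorously in \cite[Chapter~XI]{dG}, and our local limit theorem uses Nagaev's spectral method \cite{Nag}. No estimate from these works is used as an input. We need only the standard perturbation theory of an isolated simple eigenvalue \cite{Kato}.

\subsection*{Open Problems}

Our proof applies as soon as a single scale is regular, in the sense of Definition~\ref{def:reg}, with a small enough parameter.

\begin{open}
Show that the nearest-neighbor self-avoiding walk on $\Z^4$ has such a scale.
\end{open}

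\begin{open}
Identify the next term in Theorem~\ref{thm:main}. It is predicted in \cite{Dup} to have relative order $\log\log n/\log n$.
\end{open}

Section~\ref{sec:prelim} defines regular scales and proves a local limit theorem for them. Section~\ref{sec:graph} estimates the intersection graph at a regular scale, and Section~\ref{sec:prop} shows that regularity passes to the next scale. Section~\ref{sec:flow} expands $c_n$, $v_n$ and $w_n$ and proves the two theorems.

\section{Preliminary estimates and notation}\label{sec:prelim}

We write $C_0$ for absolute constants. A large absolute constant $A$ is fixed in Section~\ref{sec:prop}. The constants $C,c$ and those in $O(\cdot)$ may depend on $A$. Until Subsection~\ref{sub:final} they do not depend on $L$, $\beta$ or the scale. We write $(f\otimes f')(x,y)=f(x)f'(y)$.

\subsection{Block decomposition}

Let $\mathbb L=\Z^4$ in models (a) and (c), and let $\mathbb L$ be the even sublattice in model (b). Let $\iota\in\{1,2\}$ be its index in $\Z^4$. Let $\mathbb T$ be the Voronoi cell of the dual lattice $\{k:k\cdot\mathbb L\subset2\pi\Z\}$. It contains the ball of radius $\pi$.

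Fix a block length $t$, which is a power of two and is at least $2$ in model (b). We cut a path into \emph{pieces} $x_1,\dots,x_M$: a \emph{left end}, $M-2$ \emph{blocks} of duration $t$, and a \emph{right end}. The ends have durations in $[t,2t)$. In discrete time, a cutting time is assigned to the earlier piece. Pieces are considered up to translation, and the three types form disjoint spaces $\Omega_-,\Omega,\Omega_+$.

The \emph{base point} of a left end is its terminal point. The base point of any other piece is its initial point. Thus base points along a path differ by elements of $\mathbb L$. Let $\xi(x)$ be the displacement of $x$, and let $\tau_x(v)$ be the time it spends at position $v$ relative to its base point. Define
\[
 U(x,y;z)=1-\exp\Bigl(-\beta\sum_v\tau_x(v)\tau_y(v-z)\Bigr),\qquad z\in\mathbb L.
\]
Let $J(x,y)\in[0,1]$ be the value of $1-U$ when $y$ starts where $x$ stops.

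We also fix a unit of length $\sigma$, and write
\[
 \int\cdot\;dz=\iota\sigma^{-4}\sum_{z\in\mathbb L},\qquad
 Q(x,y)=\int U(x,y;z)\,dz,\qquad
 r(x)=1+\frac{\operatorname{diam}x}{\sigma}.
\]
Note that $U(x,y;z)=0$ unless $|z|\le\sigma(r(x)+r(y))$.

Let $m$ be the law of a random walk block weighted by $e^{-\beta I}$, where $I$ counts the intersections within the block, and divided by a constant $\Lambda>0$. Define $m_-$ and $m_+$ in the same way, with one normalizing constant for each duration. Statements about $m_\pm$ are meant for all durations. A \emph{level} is a choice of $t$, $\sigma$ and these constants. Up to the normalizing constants, $e^{-\beta I_n}d\mathbb P$ equals
\begin{equation}\label{eq:decomp}
 m_-(dx_1)\prod_{i=2}^{M-1}m(dx_i)\;m_+(dx_M)\prod_{i=1}^{M-1}J(x_i,x_{i+1})
 \prod_{l\ge k+2}(1-U_{kl}),
\end{equation}
where $U_{kl}$ is $U(x_k,x_l;\cdot)$ evaluated at the difference of the base points.

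Put $\ip f{f'}=\int_\Omega ff'\,dm$. For functions on $\Omega\cup\Omega_-$ define
\[
 T_\theta f(x)=\int J(x,y)e^{i\theta\cdot\xi(y)/\sigma}f(y)\,m(dy),\qquad T=T_0 .
\]
For $x\in\Omega\cup\Omega_-$, $y\in\Omega\cup\Omega_+$ and $k\ge1$, the weight of a gap of $k$ blocks is
\[
 K_k(x,y)=\int J(x,x_1)J(x_1,x_2)\cdots J(x_k,y)\prod_{i=1}^km(dx_i).
\]
Decomposing according to $z=\sum_i\xi(x_i)$ defines a density with $K_k(x,y)=\int K_k(x,y;z)\,dz$. Its Fourier transform is $\widehat K_k(x,y;\theta)=\int e^{i\theta\cdot z/\sigma}K_k(x,y;z)\,dz$. Finally, set
\[
 f_-=\int J(x,\cdot)\,m_-(dx),\qquad f_+=\int J(\cdot,y)\,m_+(dy).
\]

\subsection{Regular levels}

A pair of \emph{envelopes} consists of positive functions $H$ on $\Omega\cup\Omega_-$ and $H^*$ on $\Omega\cup\Omega_+$, each bounded and bounded away from zero. These two bounds are only used qualitatively. We use the norm $\|f\|=\sup|f|/H$ and the measures
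\[
 \rho=H^*Hm,\qquad \rho_-=Hm_-,\qquad\rho_+=H^*m_+ .
\]
A \emph{left weight} is either $H^*$ or a function $J(x,\cdot)/H(x)$. A \emph{right weight} is either $H$ or a function $J(\cdot,y)/H^*(y)$. Put $q=10^4$. The constant $\delta=\delta(A)>0$ below is chosen in Lemma~\ref{lem:llt}.

\begin{dfn}\label{def:reg}
A level with $\sigma\ge1$ is \emph{regular with parameter $\eps>0$} if there are envelopes $H,H^*$ and functions $0\le h\le2H$, $0\le h^*\le2H^*$ with the following properties.
\begin{itemize}
\item[(R1)] We have $Th=h$, $\int h^*(x)J(x,\cdot)\,m(dx)=h^*$ and $\ip{h^*}h=\int h\,dm_-=\int h^*dm_+=1$. Moreover,
\[
 |K_k-h\otimes h^*|\le A2^{-k}H\otimes H^*,\qquad k\ge1 .
\]
\item[(R2)] For every left weight $a$ and right weight $b$, the integrals $\int r^8ab\,dm$, $\int r^8b\,dm_-$ and $\int r^8a\,dm_+$ are at most $A$.
\item[(R3)] We have $K_1(x,y;z)\le AH(x)H^*(y)$. For $\theta\in\sigma\mathbb T$, $\|T_\theta^2\|\le1+\delta-(|\theta|^2\wedge1)/A$.
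\item[(R4)] We have $\|Q\|_{L^q(\rho_1\otimes\rho_2)}\le\eps$ for all $\rho_1,\rho_2\in\{\rho,\rho_-,\rho_+\}$, and
\[
 \bar Q:=\int Q\,d(h^*hm)^{\otimes2}\ge\eps/A .
\]
\end{itemize}
\end{dfn}

Consider a regular level. Let $\bP_M$ be the probability measure obtained from \eqref{eq:decomp} by deleting the last product and normalizing. By (R1), the normalizing constant is $1+O(2^{-M})$. We always take $M$ large.

A \emph{run} is a sequence of consecutive pieces $x_i,\dots,x_j$. Its \emph{internal weight} is the product of its measures $m$ or $m_\pm$ and of the factors $J$ between its pieces. Let $\bP_\infty$ be the stationary chain of blocks in which a run has law $h^*(x_i)h(x_j)$ times its internal weight. The \emph{envelope measure} $\env$ of a run is $H^*(x_i)H(x_j)$ times its internal weight. Here $H^*(x_i)$ is omitted if $x_i$ is a left end, and $H(x_j)$ is omitted if $x_j$ is a right end.

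By (R1) and (R2), we have $K_k\le CH\otimes H^*$, $f_-\le AH^*$, $f_+\le AH$, and $T^kH\le CH$ for all $k\ge0$, with the mirror bound for $H^*$. This gives the following facts, which we use freely.
\begin{itemize}
\item The marginal of a run under $\bP_M$, under $\bP_\infty$, or under the envelope measure of a longer run, is at most $C\env$. For a single piece, $\env$ is $\rho$ or $\rho_\pm$.
\item For a run of blocks $x_i,\dots,x_j$,
\begin{equation}\label{eq:bulk}
 |\bP_M-\bP_\infty|\le C2^{-\min(i,M-j)}\,\env .
\end{equation}
\end{itemize}

\subsection{Local limit estimates}

Let $\varphi_k(z)=(2\pi k)^{-2}\exp(-|z|^2/(2k\sigma^2))$. Then
\begin{equation}\label{eq:flat}
 \varphi_k(z)=(2\pi k)^{-2}+O(k^{-5/2}|z|/\sigma).
\end{equation}

\begin{lemma}\label{lem:llt}
If $\delta=\delta(A)$ is small enough, then at every regular level one can multiply $\sigma$ by a factor in $[c,C]$ so that the following hold.
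\begin{itemize}
\item[(i)] For $|\theta|\le c$ there are an even function $\lambda(\theta)=1-|\theta|^2/2+O(|\theta|^4)$, projections $\Pi_\theta$ and kernels $G_\theta$ such that
\[
 \lambda(\theta)^{-k}T_\theta^k=\Pi_\theta+O(e^{-ck}),\qquad
 \lambda(\theta)^{-k}\widehat K_k(\theta)=G_\theta+O(e^{-ck})H\otimes H^* .
\]
Here $\Pi_0f=\ip{h^*}fh$ and $G_0=h\otimes h^*$. The derivatives of order at most $8$ of $\lambda$, $\Pi_\theta$ and $G_\theta/(H\otimes H^*)$ are bounded by $C$, and the error bounds hold for these derivatives too.
\item[(ii)] Uniformly in $k\ge1$, $\theta\in\sigma\mathbb T$ and $z\in\mathbb L$,
\begin{align}
 \widehat K_k(\theta)&=e^{-k|\theta|^2/2}\,h\otimes h^*+O(k^{-1/2})H\otimes H^*,\label{eq:char}\\
 K_k(z)&=\varphi_k(z)\,h\otimes h^*+O(k^{-5/2})H\otimes H^*.\label{eq:llt}
\end{align}
In particular, $K_k(z)\le Ck^{-2}H\otimes H^*$.
\item[(iii)] Let $s=k+k'$. For any choice of signs, the convolution of $K_k(x,y;\pm\,\cdot)$ and $K_{k'}(x',y';\pm\,\cdot)$ at $z$ equals
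\[
 \varphi_s(z)h(x)h^*(y)h(x')h^*(y')
 +O\bigl(s^{-5/2}+s^{-2}e^{-c(k\wedge k')}\bigr)H(x)H^*(y)H(x')H^*(y').
\]
\item[(iv)] The total displacement $\Sigma_k$ of a run of $k$ blocks satisfies
\[
 \bE_\infty|\Sigma_k|^8\le\sigma^8(C_0k^4+Ck^3),\qquad\int|\Sigma_k|^8\,d\env\le C\sigma^8k^4 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The map $\theta\mapsto T_\theta$ is smooth in operator norm, because $\xi$ has all moments and $H$ is bounded above and below. By (R2), its derivatives of order at most $8$ have norm at most $A$. By (R1), $\|T^k-\Pi_0\|\le C2^{-k}$. Hence the resolvent of $T$ is bounded by $C$ on $\{|w|\ge2/3,\ |w-1|\ge1/10\}$. The same then holds for $T_\theta$ when $|\theta|\le\theta_0$, for some $\theta_0=\theta_0(A)\le1$. Integrating the resolvent over the two boundary circles gives a simple eigenvalue $\lambda(\theta)$, its projection $\Pi_\theta$, and the first expansion in (i). The second expansion follows from (R2) and the identity $\widehat K_k(\cdot,y;\theta)=T_\theta^{k-1}\widehat K_1(\cdot,y;\theta)$.

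The symmetries of $\Z^4$ preserve $m$ and $J$, and hence $\lambda$. So $\lambda$ is real and even, and $\lambda(\theta)=1-d_0|\theta|^2/2+O(|\theta|^4)$ with $d_0\le C$. By (R3),
\[
 1-d_0|\theta|^2-C|\theta|^4\le\lambda(\theta)^2\le1+\delta-|\theta|^2/A .
\]
Decrease $\theta_0$ so that $C\theta_0^2\le1/(4A)$, and choose $\delta=\theta_0^2/(4A)$. Taking $|\theta|=\theta_0$ gives $d_0\ge1/(2A)$. Also, (R3) gives $\|T_\theta^2\|\le1-c$ for $|\theta|\ge\theta_0$. We replace $\sigma$ by $\sigma\sqrt{d_0}$ and rescale $\theta_0$ accordingly. This proves (i).

For $|\theta|\le\theta_0$, part (i) gives
\begin{equation}\label{eq:low}
 \widehat K_k(\theta)=e^{-k|\theta|^2/2}h\otimes h^*+O\bigl(|\theta|e^{-ck|\theta|^2}+e^{-ck}\bigr)H\otimes H^* .
\end{equation}
On the rest of $\sigma\mathbb T$ we have $|\widehat K_k|\le Ce^{-ck}H\otimes H^*$. This proves \eqref{eq:char}. By Plancherel's identity and (R3), $\int_{\sigma\mathbb T}|\widehat K_1|^2d\theta\le C(H\otimes H^*)^2$. For $k\ge5$,
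\[
 |\widehat K_k(x,y)|\le\iint|\widehat K_1(x,x')|\,|\widehat K_{k-4}(x',y')|\,|\widehat K_1(y',y)|\,m(dx')\,m(dy').
\]
The Cauchy--Schwarz inequality in $\theta$ therefore gives
\begin{equation}\label{eq:high}
 \int_{\sigma\mathbb T\setminus\{|\theta|\le\theta_0\}}|\widehat K_k|\,d\theta\le Ce^{-ck}H\otimes H^* .
\end{equation}
Inserting \eqref{eq:low} and \eqref{eq:high} in $K_k(z)=(2\pi)^{-4}\int_{\sigma\mathbb T}e^{-i\theta\cdot z/\sigma}\widehat K_k\,d\theta$ proves \eqref{eq:llt}. For (iii), invert the product of the two transforms in the same way, applying \eqref{eq:high} to the longer gap. If all gaps are shorter than $5$, both statements follow from the density bound in (R3).

For (iv), differentiate $\ip{h^*}{T_\theta^kh}$ and $\ip{H^*}{e^{i\theta\cdot\xi/\sigma}T_\theta^{k-1}H}$ eight times at $0$. The eighth derivative of $\lambda^k$ in a coordinate direction is $105k^4+O(k^3)$, and its lower derivatives are $O(k^3)$.
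\end{proof}

Whenever a level is known to be regular, we rescale $\sigma$ as in this lemma. This changes $r$, $Q$ and the densities by bounded factors. So (R2) and the density bound in (R3) remain true with $C$ in place of $A$, and (R4) becomes $\|Q\|_q\le C\eps$ and $\bar Q\ge c\eps$.

\section{The intersection graph at a regular level}\label{sec:graph}

In this section the level is regular and $\eps$ is small. We consider one chain $(x_i)$, or two independent chains $(x_i)$ and $(y_j)$, with law $\bP_M$ or $\bP_\infty$. In the second case, the base point of $y_1$ is placed at $z\in\mathbb L$ relative to that of $x_1$, and we write $\bI[Z]=\int\bE[Z]\,dz$.

Given the pieces, we join pairs of pieces independently, each with probability $U$ evaluated at their relative position. Within one chain we do this for the pairs $(k,l)$ with $\ell:=l-k\ge2$, and speak of \emph{long edges}. Between the chains we do it for all pairs $(i,j)$, and speak of \emph{cross edges}. By \eqref{eq:decomp},
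\begin{equation}\label{eq:cond}
 \mathsf P_n=\bP_M(\;\cdot\mid\text{there is no long edge}).
\end{equation}

One intersection near a cutting time can produce several neighboring edges, and we want to count it once. Two edges are of the same \emph{kind} if both are cross edges, or both are long edges of the same chain. Two edges of the same kind are \emph{separated} if their first indices or their second indices differ by at least $2$. A present edge is \emph{primary} if every lexicographically earlier present edge of its kind is separated from it. Distinct primary edges of one kind are separated. If any edge of a given kind is present, then the first one is primary.

Let $Y_{kl}$ indicate that $(k,l)$ is a primary long edge. Let $Y$ be the number of primary long edges and $X$ the number of primary cross edges. Given the pieces, the probability that $(i,j)$ is a primary cross edge is a function
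\[
 \Phi(\mathbf x_i,\mathbf y_j;z')\le U(x_i,y_j;z')
\]
of the triples $\mathbf x_i=(x_{i-1},x_i,x_{i+1})$ and $\mathbf y_j$, and of the relative position $z'$ of $x_i$ and $y_j$. Triples are truncated at the ends of a chain. The same function describes primary long edges with $\ell\ge4$. Set
\[
 F_{ij}=\int\Phi(\mathbf x_i,\mathbf y_j;z')\,dz'\le Q(x_i,y_j),\qquad
 \gamma=\bE_\infty F_{00},\qquad g=\frac{\gamma}{4\pi^2}.
\]

\subsection{Edge probabilities}

\begin{lemma}\label{lem:edge}
\begin{itemize}
\item[(i)] A long edge $(k,l)$ is present with probability at most $C\eps\ell^{-2}$. This bound also holds under $\env$, and with an additional factor $r(x_i)^2$ for $i\in\{k-1,k,l,l+1\}$.
\item[(ii)] We have $p_\ell:=\bE_\infty Y_{0\ell}=g\ell^{-2}+O(\eps\ell^{-5/2})$.
\item[(iii)] Let $(i,j)$ and $(i+a,j+b)$ be separated cross edges, and let $s=|a|+|b|$. Then $\bI[\text{both are present}]\le C\eps^2s^{-2}$, also under $\env$. For stationary chains,
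\[
 \bI[\text{both are primary}]=\gamma gs^{-2}+O\bigl(\eps^2s^{-5/2}+\eps^2s^{-2}e^{-c(|a|\wedge|b|)}\bigr).
\]
\item[(iv)] We have $\bar Q/10\le\gamma\le\bar Q$. In particular, $c\eps\le g\le C\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Integrate over the blocks strictly between $k$ and $l$. By \eqref{eq:llt}, the result is at most $C\ell^{-2}Q(x_k,x_l)H(x_k)H^*(x_l)$. Now use (R2), (R4) and the Cauchy--Schwarz inequality.

(ii) By (i) we may assume $\ell\ge4$. Fix the two triples. We integrate $\Phi(z')$ against $K_{\ell-3}(x_1,x_{\ell-1};z'-\xi(x_0)-\xi(x_1))$. On the support of $\Phi$, the last argument has length at most $C\sigma\sum r$, where the sum runs over the six pieces. Apply \eqref{eq:llt} and \eqref{eq:flat}. In the main term the two triples are independent and stationary, so it equals $\gamma(2\pi(\ell-3))^{-2}$. The error is at most $C\ell^{-5/2}$ times the integral of $Q\sum r$ under $\env\otimes\env$, and this integral is $O(\eps)$.

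(iii) Suppose that $|a|\ge|b|$. Integrate over $z$ and over the blocks strictly between $i$ and $i+a$. This leaves $Cs^{-2}Q(x_i,y_j)Q(x_{i+a},y_{j+b})$ under a product of envelope measures, and the first claim follows from Cauchy--Schwarz. For the second claim we may assume $|a|,|b|\ge4$. Given the four triples, the relative positions at the two edges differ by a fixed vector plus a signed sum of the two gap displacements. We argue as in (ii), with Lemma~\ref{lem:llt}(iii) in place of \eqref{eq:llt}. The main term is $\gamma^2(2\pi(s-6))^{-2}$.

(iv) Clearly $\gamma\le\bar Q$. Suppose that the cross edge $(0,0)$ is present, and that no cross edge at $\ell^\infty$-distance exactly $2$ from it is present. Then the first present edge in $\{-1,0,1\}^2$ is primary. So (iii) gives $\bar Q\le9\gamma+C\eps^2$, and we use $\bar Q\ge c\eps$.
\end{proof}

\subsection{Overlapping edges}

Put $\eps_1=\eps^{0.999}$.

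\begin{lemma}\label{lem:overlap}
Two separated long edges are both present with probability at most $C\eps_1^2$. For one cross edge and one long edge, $\bI[\text{both are present}]\le C\eps_1^2$. Moreover, $\bI[\text{all are present}]\le C\eps_1^3$ for each of the following families:
\begin{itemize}
\item[(i)] one cross edge, and two long edges that are separated or lie on different chains;
\item[(ii)] three pairwise separated cross edges;
\item[(iii)] two separated cross edges $(i,j)$, $(i',j')$ with $i\le i'$, and a long edge $(k,l)$ of the first chain, provided that $|j-j'|\ge2$ or $[k,l]\not\subset[i-1,i'+1]$.
\end{itemize}
The same holds with the two chains exchanged.
\end{lemma}

\begin{proof}
The joint law of the two pieces of an edge is at most $C\rho_1\otimes\rho_2$, with $\rho_1,\rho_2$ as in (R4). So their value of $Q$ exceeds $\eps_1$ with probability at most $C(\eps/\eps_1)^q=C\eps^{10}$. We may therefore replace each kernel $U$ by $\widetilde U=U\1\{Q\le\eps_1\}$ at a cost $O(\eps^5)$. For $\bI$, this follows by integrating one cross edge over $z$ and using Cauchy--Schwarz.

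We now remove the edges one at a time. Suppose that a block $x_b$ is not an endpoint of any remaining edge, and that its displacement enters the relative position of exactly one remaining edge. Integrate over $x_b$ with all other pieces fixed. By (R3), the result is
\[
 \int K_1(x_{b-1},x_{b+1};u)\,\widetilde U(\pm u+\mathrm{const})\,du\le C\eps_1H(x_{b-1})H^*(x_{b+1}).
\]
Thus the edge is removed with a factor $C\eps_1$, and the run containing $x_b$ splits into two runs with envelope measures. We may measure $z$ at whichever cross edge we like. The last remaining cross edge is removed by integrating over $z$, again with a factor $\eps_1$.

A single long edge $(k,l)$ is removed with the block $k+1$. Consider two separated long edges $(k,l)$ and $(k',l')$. Up to exchanging them, either $k'\ge k+2$ or $l'\le l-2$. We first remove $(k,l)$, using the block $k+1$ in the first case and $l-1$ in the second. The other edge lies within one of the resulting runs and is removed next. This proves the first claim. The second claim and (i) follow by integrating over $z$ first.

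For two separated cross edges, there is a block strictly between their endpoints on one of the chains. It removes one edge, and the integral over $z$ removes the other.

In (ii), we claim that on at least one chain the endpoints do not form a set of consecutive integers. Suppose that they do on both chains. If the first indices take three distinct values, the middle edge differs from each of the others by at least $2$ in the second index, which is impossible. The same applies to the second indices. So all three edges lie in a $2\times2$ square, which is also impossible. Hence some block that is not an endpoint has one edge on one side and two on the other. We use it to remove the single edge, and then remove the remaining pair.

In (iii), if $|j-j'|\ge2$, we first remove both cross edges, using a block of the second chain and the integral over $z$. Otherwise $k\le i-2$ or $l\ge i'+2$, and we first remove the long edge, using the block $k+1$ or $l-1$ respectively.
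\end{proof}

\section{Propagation of regularity}\label{sec:prop}

We first show that (R1) follows from a pointwise upper bound which is almost attained on average.

\begin{lemma}\label{lem:gap}
Suppose that a level and a pair of envelopes satisfy (R2) and
\begin{gather}
 K_1\le H\otimes H^*,\qquad TH\le2H,\qquad\ip{H^*}H\le1+\zeta,\label{eq:upper}\\
 \ip{H^*}{T^2H}\ge1-\zeta,\qquad\ip{f_-}H\ge1-\zeta,\qquad\ip{H^*}{f_+}\ge1-\zeta,\label{eq:lower}
\end{gather}
where $\zeta$ is small enough. Then one can multiply $m$ by a factor $1+O(\zeta)$, and $m_\pm$ by factors at most $1+C\zeta$, so that (R1) holds with an absolute constant $C_0$ in place of $A$. Moreover, $h\le(1+C\zeta)H$ and $h^*\le(1+C\zeta)H^*$.
\end{lemma}

\begin{proof}
Let $Pf=\ip{H^*}fH$. The operators $T^2$ and $P-T^2$ are positive. So for $|f|\le H$,
\[
 |T^2(P-T^2)f|\le\ip{H^*}{(P-T^2)H}\,H\le4\zeta H .
\]
The operator $T^2P$ has rank one, norm at most $1+O(\zeta)$, and trace $\ip{H^*}{T^2H}=1+O(\zeta)$. Hence $T^4$ is within $O(\zeta)$ of a rank-one projection of norm $1+O(\zeta)$. It follows that $T^4$ has a simple real eigenvalue $\lambda_0^4$, with $\lambda_0=1+O(\zeta)$. Its spectral projection $\Pi$ satisfies $\|\Pi\|\le1+O(\zeta)$ and $\|T^4(1-\Pi)\|=O(\zeta)$.

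The projection $\Pi=\lim_k(T/\lambda_0)^{4k}$ is positive and commutes with $T$. So $h=\Pi H$ is nonnegative and nonzero, and $Th=\lambda_0h$. Divide $m$ by $\lambda_0$. Then $\|T\|\le3$, and hence $\|T^k-\Pi\|\le C_02^{-k}$.

Write $\Pi f=\psi(f)h$, where $\psi$ is a positive functional with $\psi(H)=1$. Set $h^*(y)=\psi(K_1(\cdot,y))$. The bounds on $h$ and $h^*$ are immediate. The identity $K_k(\cdot,y)=T^{k-1}K_1(\cdot,y)$ gives the estimate in (R1). Letting $k\to\infty$ in $T^{k+1}f=\int K_k(\cdot,y)f(y)\,m(dy)$ shows that $\psi=\ip{h^*}\cdot$, so $\ip{h^*}h=1$. Letting $k\to\infty$ in $K_{k+1}(x,y)=\int K_k(x,x')J(x',y)\,m(dx')$ gives the eigenvalue equation for $h^*$.

Finally, the upper bounds on $h$, $h^*$ and $\ip{H^*}H$, together with $\ip{h^*}h=1$, imply
\[
 \ip{H^*}{|H-h|}+\ip{|H^*-h^*|}H=O(\zeta).
\]
Since $f_-\le AH^*$, we get $\int h\,dm_-=\ip{f_-}h\ge1-C\zeta$. Likewise $\int h^*dm_+\ge1-C\zeta$. Divide $m_\pm$ by these numbers.
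\end{proof}

\begin{lemma}\label{lem:base}
Let $A$ be a large enough absolute constant. Put $\eps^\circ=L^{-4}$ in model (a), and $\eps^\circ=\beta$ in models (b) and (c). If $\eps^\circ$ is small enough, there is a regular level with parameter $C_0\eps^\circ$.
\end{lemma}

\begin{proof}
Take $(t,\sigma)=(1,L)$, $(2,1)$ and $(1,1)$ in models (a), (b) and (c) respectively. Take $H=H^*=1$, and start with all normalizing constants equal to one. All weights are at most one, so \eqref{eq:upper} holds, and (R2) and the density bound in (R3) hold with an absolute constant. The three quantities in \eqref{eq:lower} are at least $c_{4t}\ge1-C_0\eps^\circ$. Thus Lemma~\ref{lem:gap} gives (R1).

For the Fourier bound we use the following observation:
\begin{equation}\label{eq:dom}
 0\le f\le F\quad\Longrightarrow\quad|\widehat f(\theta)|\le\tfrac12\bigl(\widehat F(0)+|\widehat F(\theta)|\bigr).
\end{equation}
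Indeed, $|\widehat f(\theta)|=\int f(z)\cos(\theta\cdot z/\sigma+\alpha)\,dz$ for some $\alpha$, and $f\cos\le F(1+\cos)/2$. Let $F$ be the density of $S_t$. In all three models, $1-|\widehat F(\theta)|\ge(|\theta|^2\wedge1)/C_0$ on $\sigma\mathbb T$. This follows from the explicit characteristic functions; in model (a) one uses the product of Dirichlet kernels. Since
\begin{equation}\label{eq:Tnorm}
 \|T_\theta^2\|\le\ip{H^*}H\,\sup\frac{|\widehat K_1(\theta)|}{H\otimes H^*},
\end{equation}
we obtain (R3). Finally, $Q\le C_0\eps^\circ$ for any two pieces and $Q\ge\eps^\circ/2$ for any two blocks. This gives (R4).
\end{proof}

\begin{prop}\label{prop:step}
Let $A$ be a large enough absolute constant, and let $N$ be a large enough power of two. Suppose that a level with block length $t$ is regular with parameter $\eps\le\eps_*(A,N)$. Then there is a regular level with block length $Nt$ and parameter $\eps'\in[c\eps,C\eps]$. The constants $c,C$ do not depend on $N$.
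\end{prop}

\begin{proof}
Primes refer to the new level. We write $o(1)$ for quantities that can be made arbitrarily small, for fixed $A$, by taking $N$ large and then $\eps$ small.

A new block is a run of $N$ old blocks. A new end is a run of between $N$ and $2N$ old pieces, one of which is an old end. Let $m'$ and $m'_\pm$ be the internal weights of these runs, multiplied by the factors $1-U_{kl}$ within them. Put $\sigma'=\sigma\sqrt N$ and $\vartheta=N^{-1/8}$, and define
\[
 H'(x)=(h+\vartheta H)(x_{\rm last}),\qquad H^{*\prime}(y)=(h^*+\vartheta H^*)(y_{\rm first}).
\]
Here $x_{\rm last}$ is the last old block of $x$, and $y_{\rm first}$ is the first old block of $y$. For upper bounds we discard all factors $1-U_{kl}$ between non-consecutive old pieces. In particular, $J'(x,y)\le J(x_{\rm last},y_{\rm first})$.

\medskip\noindent\emph{Step 1: moments.}
Consider one of the measures $ab\,m'$, $b\,m'_-$, $a\,m'_+$ in (R2). Let $\nu$ be the larger measure obtained by discarding factors as above. Call the first and last $n_1=\lceil N^{1/4}\rceil$ old pieces \emph{outer}, and the others \emph{central}.

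Integrating out the left outer pieces puts one of the following weights on the first central block:
\[
 \frac{K_{n_1}(x_{\rm last},\cdot)}{H'(x)},\qquad
 \int(h^*+\vartheta H^*)(u)K_{n_1-1}(u,\cdot)\,m(du),\qquad
 \int K_{n_1-1}(u,\cdot)\,m_-(du).
\]
By (R1), each is at most $(1+C\vartheta)h^*+C\vartheta^{-1}2^{-n_1}H^*$. The same applies on the right. Hence the marginal of the central run satisfies
\begin{equation}\label{eq:central}
 \nu\le(1+C\vartheta)\bP_\infty+C\vartheta^{-2}2^{-n_1}\env .
\end{equation}
In particular, $\nu$ has mass at most $1+o(1)$.

By (R1) and (R2), every old piece satisfies $\int r^8d\nu\le C\vartheta^{-2}$. So the outer pieces contribute at most $Cn_1\vartheta^{-1/4}N^{-1/2}=o(1)$ to the $L^8(\nu)$ norm of $r'$. Under $\bP_\infty$, Lemma~\ref{lem:llt}(iv) and a dyadic decomposition give
\[
 \Bigl\|\max_{k\le2N}|\Sigma_k|\Bigr\|_8
 \le\sigma\sum_{k=2^j\le2N}\Bigl(\frac{2N}k\Bigr)^{1/8}\bigl(C_0k^{1/2}+Ck^{3/8}\bigr)\le(C_0+o(1))\sigma' .
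\]
The largest diameter of a single block has $L^8$ norm at most $C\sigma N^{1/8}$. The last term of \eqref{eq:central} contributes at most $C\vartheta^{-2}2^{-n_1}N^4=o(1)$ to the eighth moment. Thus (R2) holds at the new level with a constant $C_0$ that does not depend on $A$.

\medskip\noindent\emph{Step 2: mixing.}
By (R1),
\[
 K_1'(x,y)\le K_N(x_{\rm last},y_{\rm first})\le H'(x)H^{*\prime}(y).
\]
Similarly, $T'H'(x)\le T^N(h+\vartheta H)(x_{\rm last})\le2H'(x)$, and
\[
 \ip{H^{*\prime}}{H'}'\le\ip{h^*+\vartheta H^*}{T^{N-1}(h+\vartheta H)}\le1+C\vartheta .
\]
This is \eqref{eq:upper}. For \eqref{eq:lower}, bound the new envelopes below by $h$ and $h^*$. Each quantity in \eqref{eq:lower} is then at least the probability that a run of at most $3N$ old pieces has no long edge, under a probability measure bounded by $C\env$. By Lemma~\ref{lem:edge}(i), this is at least $1-C\eps N$. So Lemma~\ref{lem:gap} applies with $\zeta=o(1)$ and gives (R1). The new normalization costs a factor at most $1+o(1)$ in all our upper bounds.

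\medskip\noindent\emph{Step 3: densities.}
The new measure $dz$ is $N^{-2}$ times the old one. By \eqref{eq:llt},
\[
 K_1'(x,y;z)\le(1+o(1))N^2K_N(x_{\rm last},y_{\rm first};z)
 \le\bigl((2\pi)^{-2}+o(1)\bigr)H'(x)H^{*\prime}(y),
\]
because $N^{-1/2}\vartheta^{-2}=o(1)$. In the same way, \eqref{eq:char}, \eqref{eq:dom} and \eqref{eq:Tnorm} give
\[
 \|(T'_\theta)^2\|\le\tfrac12\bigl(1+e^{-|\theta|^2/2}\bigr)+o(1)\le1+\delta-\tfrac16(|\theta|^2\wedge1),\qquad\theta\in\sigma'\mathbb T .
\]
This is (R3).

\medskip\noindent\emph{Step 4: intersections.}
If $x$ and $y$ consist of the old pieces $x_i$ and $y_j$, then
\begin{equation}\label{eq:subadd}
 Q'(x,y)\le N^{-2}\sum_{i,j}Q(x_i,y_j).
\end{equation}
The measures $\rho'$ and $\rho'_\pm$ are at most $(1+o(1))\nu$, with $\nu$ as in Step 1. For these choices of $\nu$, every old piece has marginal at most $C\rho$ or $C\rho_\pm$. So the terms of \eqref{eq:subadd} that involve an outer piece have total $L^q$ norm at most $C\eps n_1/N=o(1)\eps$.

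For the central terms we use \eqref{eq:central}, whose last term again contributes $o(1)\eps$. Under $\bP_\infty\otimes\bP_\infty$, expand the $q$th power of the sum. If the $q$ indices on each chain are pairwise at least $n_1$ apart, then by (R1) the term has expectation $\bar Q^q+O(2^{-n_1}\eps^q)$. The other terms form a fraction $O(n_1/N)$ of the total, and each is $O(\eps^q)$ by H\"older's inequality. There are at most $4N^2$ pairs $(i,j)$, so
\[
 \|Q'\|_q\le4\bar Q+o(1)\eps\le5\bar Q=:\eps' .
\]

It remains to bound $\bar Q'$ from below. Let $\nu$ be the measure corresponding to $\rho'$. The new stationary law of a block and the old stationary law of $N$ blocks are both at most $(1+o(1))\nu$, and $\nu$ has mass $1+o(1)$. So these two laws are within $o(1)$ in total variation. By \eqref{eq:subadd}, $\|Q'\|_{L^2(\nu\otimes\nu)}\le C\eps$. Therefore $\bar Q'=\bE_\infty Q'+o(1)\eps$. Let $X$ count the primary cross edges in $\{1,\dots,N\}^2$ for two old stationary chains. By Lemma~\ref{lem:edge}(iii),
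\[
 \bE_\infty Q'\ge N^{-2}\,\bI\Bigl[X-\binom X2\Bigr]\ge\gamma-C\eps^2N^2 .
\]
By Lemma~\ref{lem:edge}(iv), $\bar Q'\ge\bar Q/11=\eps'/55$. This is (R4).

Every constant obtained for the new level is absolute. We fix $A$ larger than all of them, and larger than those in Lemma~\ref{lem:base}.
\end{proof}

\section{From long edges to logarithmic corrections}\label{sec:flow}

Proposition~\ref{prop:step} controls the parameter only up to a constant factor at each step. To follow it precisely, we compare it with quantities that do not refer to any level. Define $W_n$ as $w_n$, but with $\iota\sum_{z\in\mathbb L}$ in place of $\sum_{z\in\Z^4}$. Thus $W_n=w_n$ except in model (b). Put $\kappa=1/2000$.

\subsection{Three expansions}

\begin{prop}\label{prop:exp}
At a regular level with small parameter $\eps$, there are numbers $b_1,\dots,b_7$, with $|b_3|,|b_5|\le\eps^{1/2}$, such that the following holds. If $n=Mt$ for an integer $M$ with
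\begin{equation}\label{eq:window}
 \eps^{-1/100}\le M\le\eps^{-3/100},
\end{equation}
then
\begin{align}
 \log c_n&=b_1M+b_2+g\log M+O(\eps^{1+\kappa}),\label{eq:E1}\\
 \frac{v_n}{4\sigma^2}&=M\bigl\{1+b_3+g\log M+O(\eps^{1+\kappa})\bigr\}+b_4,\label{eq:E2}\\
 \frac{W_n}{\gamma\sigma^4}&=M^2\bigl\{1+b_5-2g\log M+O(\eps^{1+\kappa})\bigr\}+b_6M+b_7.\label{eq:E3}
\end{align}
\end{prop}

In the proof, both ends have duration $t$, and $\bP=\bP_M$. The letters $\alpha,\alpha'$ denote numbers that depend on the level but not on $M$, and may change from line to line. By \eqref{eq:window}, terms of size $M^Ce^{-c\sqrt M}$ are $O(\eps^{10})$. Lemmas~\ref{lem:edge} and~\ref{lem:overlap} give
\begin{equation}\label{eq:bonf}
 \1\{Y=0\}=1-Y+O\Bigl(\binom Y2\Bigr),\qquad\bE Y\le C\eps M,\qquad\bE\binom Y2\le C\eps_1^2M^4 .
\end{equation}

\begin{proof}[Proof of \eqref{eq:E1}]
By \eqref{eq:decomp} and \eqref{eq:bonf},
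\[
 \log c_n=\alpha M+\alpha'-\bE Y+O(\eps_1^2M^4).
\]
Put $d=\min(k,M-l)$. By \eqref{eq:bulk} and Lemma~\ref{lem:edge}(i),
\begin{equation}\label{eq:Ykl}
 \bE Y_{kl}=p_\ell+O(\eps\ell^{-2}2^{-d}).
\end{equation}
The sum of the differences $\bE Y_{kl}-p_\ell$ equals $\alpha+O(\eps/M)$. Indeed, the terms with $\ell>M/4$ or $d>M/4$ sum to $O(\eps/M)$. In each other term, moving the farther end to infinity changes the term by $O(2^{-M/2})$, by (R1). Next, Lemma~\ref{lem:edge}(ii) gives
\begin{align*}
 \sum_{\ell=2}^{M-1}(M-\ell)p_\ell
 &=M\sum_{\ell\ge2}p_\ell-M\sum_{\ell\ge M}p_\ell-\sum_{\ell<M}\ell p_\ell\\
 &=\alpha M+\alpha'-g\log M+O(\eps M^{-1/2}).
\end{align*}
By \eqref{eq:window}, all the errors are $O(\eps^{1+\kappa})$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:E2}]
We have $\|S_n\|_8\le C\sigma M$ under $\bP$. By \eqref{eq:cond}, \eqref{eq:bonf} and H\"older's inequality,
\begin{equation}\label{eq:vcov}
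 v_n=\bE|S_n|^2-\sum_{k,l}\Cov(|S_n|^2,Y_{kl})+O(\sigma^2\eps_1^{3/2}M^6).
\end{equation}
By Lemma~\ref{lem:llt}(i), $\bE|S_n|^2=4\sigma^2(M+b_4+O(e^{-cM}))$ with $b_4=O(1)$.

If the edge $(k,l)$ is present, the total displacement of the pieces $k-1,\dots,l+1$ has length at most $2\sigma\sum_ir(x_i)$, where $i\in\{k-1,k,l,l+1\}$. Apply Lemma~\ref{lem:llt}(i) to the blocks on each side of this run, and Lemma~\ref{lem:edge}(i) to the run itself. For small $\theta$ this gives
\[
 \bE\bigl[e^{i\theta\cdot S_n/\sigma}Y_{kl}\bigr]=\lambda(\theta)^{M-\ell}\bigl\{B_\ell(\theta)+O(\eps\ell^{-2}e^{-cd})\bigr\}.
\]
Here $B_\ell$ does not depend on $k$ or $M$, it has $C^2$ norm $O(\eps\ell^{-2})$, and the error bound holds in $C^2$. Take the Laplacian at $0$, and use $\nabla\lambda(0)=0$ and $\Delta\lambda(0)=-4$. We obtain
\[
 \sigma^{-2}\bE\bigl[|S_n|^2Y_{kl}\bigr]=4(M-\ell)\bE Y_{kl}-\Delta B_\ell(0)+O(\eps\ell^{-2}e^{-cd}).
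\]
The term $4M\bE Y_{kl}$ cancels in the covariance. By \eqref{eq:Ykl} and Lemma~\ref{lem:edge}(ii),
\[
 \sigma^{-2}\Cov(|S_n|^2,Y_{kl})=-\frac{4g}\ell+e_\ell+O(\eps\ell^{-1}e^{-cd}),
\]
where $e_\ell=O(\eps\ell^{-3/2})$ does not depend on $k$ or $M$. The sum over $(k,l)$ is $-4gM\log M+\alpha M+O(\eps M^{1/2})$, with $\alpha=O(\eps)$. Insert this in \eqref{eq:vcov}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:E3}]
We use two chains, and $Y$ counts the primary long edges of both. By \eqref{eq:cond},
\[
 \sigma^{-4}W_n=\bI[X\ge1,\,Y=0]\big/\bP(Y=0).
\]
We have $\1\{X\ge1\}=X-\binom X2+O(\binom X3)$. By \eqref{eq:bonf} and parts (i) and (ii) of Lemma~\ref{lem:overlap},
\begin{equation}\label{eq:three}
 \sigma^{-4}W_n=\sum_{i,j}\bE F_{ij}-\sum_{i,j}\Cov(F_{ij},Y)-\bI\Bigl[\binom X2\1\{Y=0\}\Bigr]+O(\eps_1^3M^6).
\end{equation}
We treat the three terms in turn.

\medskip\noindent\emph{One cross edge.}
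By (R1), the pieces to the left of the triple $\mathbf x_i$ put on it a weight $h^*+O(2^{-i})H^*$, which depends only on $i$. Those to the right put a weight $h+O(2^{-(M-i)})H$, which depends only on $M-i$. So the law of $\mathbf x_i$ is the sum of the stationary law, a correction of size $2^{-i}$ depending only on $i$, a correction of size $2^{-(M-i)}$ depending only on $M-i$, and an error of size $2^{-M}$. Sizes are relative to envelope measures, and the triples containing an end are absorbed in the corrections.

Summing over $i$ gives $M$ times the stationary law, plus a signed measure that does not depend on $M$, plus an error of size $M2^{-M}$. The same holds for the second chain. Hence
\begin{equation}\label{eq:t1}
 \sum_{i,j}\bE F_{ij}=\gamma M^2+\alpha M+\alpha'+O(\eps^{10}).
\end{equation}

\medskip\noindent\emph{A cross edge and a long edge.}
By symmetry, consider a long edge $(k,l)$ of the first chain. Let $F$ be the average of $F_{ij}$ over the second chain. It is a function of $\mathbf x_i$ with $L^q(\env)$ norm $O(\eps)$. Put $u=\min(|i-k|,|i-l|)$. We claim that, for finite and for stationary chains,
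\begin{equation}\label{eq:cov}
 |\Cov(F,Y_{kl})|\le C\eps_1^2\bigl(\ell^{-5/2}\1\{k<i<l\}+\ell^{-3/2}e^{-cu}\bigr).
\end{equation}
If $u\le4$, H\"older's inequality bounds the covariance by $C\eps(\eps\ell^{-2})^{1-1/q}$, which suffices. If $u>4$ and $i\notin[k,l]$, apply (R1) to the gap between $\mathbf x_i$ and the run $k-1,\dots,l+1$. With Lemma~\ref{lem:edge}(i), this gives the bound $C\eps^2\ell^{-2}2^{-u}$.

Suppose that $u>4$ and $k<i<l$. Argue as in Lemma~\ref{lem:edge}(ii), once with \eqref{eq:llt} and once with Lemma~\ref{lem:llt}(iii) for the gaps on the two sides of $\mathbf x_i$. This gives
\begin{align*}
 \bE Y_{kl}&=(2\pi\ell)^{-2}\Theta+O(\eps\ell^{-5/2}),\\
 \bE[FY_{kl}]&=(2\pi\ell)^{-2}\Theta\,\bE_\infty F+O(\eps^2\ell^{-5/2}+\eps^2\ell^{-2}e^{-cu}).
\end{align*}
The number $\Theta=O(\eps)$ is the same in both lines. It is the integral of $\int\Phi\,dz'$ over the runs up to $k+1$ and from $l-1$, with weights $h$ and $h^*$ on their inner sides. Since $\bE F=\bE_\infty F+O(\eps2^{-u})$, the claim \eqref{eq:cov} follows.

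By \eqref{eq:cov}, the sum over all $(k,l)$ is $O(\eps_1^2)$. The edges with an endpoint farther than $\sqrt M$ from $i$ contribute $O(\eps_1^2M^{-1/4})$. If $i$ and $j$ are at least $2\sqrt M$ from the ends, then by \eqref{eq:bulk} the remaining terms agree with their stationary values up to $O(2^{-\sqrt M})$. There are $O(M^{3/2})$ other pairs $(i,j)$. Thus
\begin{equation}\label{eq:t2}
 \sum_{i,j}\Cov(F_{ij},Y)=\alpha M^2+O(\eps_1^2M^{7/4}),\qquad\alpha=O(\eps_1^2).
\end{equation}

\medskip\noindent\emph{Two cross edges.}
Consider separated cross edges $(i,j)$ and $(i+a,j+b)$, and put $s=|a|+|b|$. Let $E$ be the event that both are primary. If $|a|\wedge|b|\le1$, we add one more requirement to $E$: on each chain, no long edge has both endpoints within distance $1$ of the interval spanned by the two cross edges. By Lemma~\ref{lem:overlap}(iii), in either case
\[
 \bI[\text{both are primary},\,Y=0]=\bI[E]+O(\eps_1^3M^2).
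\]
Let $f(a,b)$ be the value of $\bI[E]$ for stationary chains, and set $f(a,b)=0$ if $|a|,|b|\le1$. By \eqref{eq:bulk} and Lemma~\ref{lem:edge}(iii), we have $|\bI[E]-f(a,b)|\le C\eps^2s^{-2}2^{-d}$, where $d$ is now the least distance from the four indices to the ends. These errors sum to $O(\eps^2M\log M)$.

Lemma~\ref{lem:edge}(iii) also gives, for $u\ge1$,
\[
 \sum_{|a|+|b|\ge u}\bigl|f(a,b)-\gamma gs^{-2}\bigr|\le C\eps^2u^{-1/2}.
\]
There are $4s$ pairs $(a,b)$ with $|a|+|b|=s$. Subtracting $\sum_{s\le M}4/s$ from the next sum leaves a Riemann sum with an integrable singularity, so
\[
 \sum_{\substack{|a|,|b|<M\\ s>0}}\Bigl(1-\frac{|a|}M\Bigr)\Bigl(1-\frac{|b|}M\Bigr)s^{-2}=4\log M+\mathrm{const}+O\Bigl(\frac{\log M}M\Bigr).
\]
Each unordered pair of edges is counted twice, and therefore
\begin{equation}\label{eq:t3}
 \bI\Bigl[\binom X2\1\{Y=0\}\Bigr]=2\gamma gM^2\log M+\alpha M^2+O(\eps^2M^{3/2}+\eps_1^3M^6),
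\end{equation}
with $\alpha=O(\eps^2)$.

Insert \eqref{eq:t1}, \eqref{eq:t2} and \eqref{eq:t3} in \eqref{eq:three}, and divide by $\gamma\ge c\eps$. By \eqref{eq:window}, the largest error is of order $\eps^{-1}\eps_1^2M^{7/4}\le\eps^{1+\kappa}M^2$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:two}}\label{sub:final}

\noindent\emph{Step 1: the recursion.}
We remove the unknown constants by taking differences. Define
\[
 \mathcal C_n=\frac{c_n^2}{c_{2n}},\qquad
 \mathcal V_n=\frac{v_{2n}-v_n}{4n},\qquad
 \mathcal W_n=\frac{W_{4n}-3W_{2n}+2W_n}{6n^2},\qquad
 \mathcal G_n=\frac{\mathcal W_n}{4\pi^2\mathcal V_n^2}.
\]
Suppose that $n=Mt$ at a regular level, and that $M$ and $8M$ satisfy \eqref{eq:window}. Proposition~\ref{prop:exp} gives
\begin{align*}
 \log\mathcal C_n&=b_2+g\log(M/2)+O(\eps^{1+\kappa}),\\
 \mathcal V_n&=\sigma^2t^{-1}\bigl\{1+b_3+g\log(4M)+O(\eps^{1+\kappa})\bigr\},\\
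 \mathcal W_n&=\gamma\sigma^4t^{-2}\bigl\{1+b_5-2g\log(2^{10/3}M)+O(\eps^{1+\kappa})\bigr\}.
\end{align*}
In particular,
\begin{equation}\label{eq:match}
 \mathcal G_n=g\{1+O(\eps^{1/2})\},\qquad\mathcal V_n=\sigma^2t^{-1}\{1+O(\eps^{1/2})\}.
\end{equation}
Comparing $n$ with $2n$, and using $c\eps\le g\le C\eps$, we obtain
\begin{align}
 \mathcal G_{2n}^{-1}&=\mathcal G_n^{-1}+4\log2+O(\mathcal G_n^\kappa),\label{eq:rec1}\\
 \log(\mathcal C_{2n}/\mathcal C_n)&=\mathcal G_n\log2+O(\mathcal G_n^{1+\kappa}),\label{eq:rec2}\\
 \log(\mathcal V_{2n}/\mathcal V_n)&=\mathcal G_n\log2+O(\mathcal G_n^{1+\kappa}).\label{eq:rec3}
\end{align}

\medskip\noindent\emph{Step 2: all levels are regular.}
Fix $N$ large, and then $\eps_*$ so small that all the results above apply when $\eps\le\eps_*$. Start from the level of Lemma~\ref{lem:base}, with block length $t_0$ and parameter $\eps^{(0)}$. Apply Proposition~\ref{prop:step} for as long as the parameter is at most $\eps_*$. This gives levels with block lengths $t_k=N^kt_0$ and parameters $\eps^{(k)}$.

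Let $n_k$ be the largest power of two not exceeding $t_k(\eps^{(k)})^{-1/50}$. Since $\eps^{(k+1)}/\eps^{(k)}\in[c,C]$ and $N$ is large, we have $2n_k\le n_{k+1}\le CNn_k$. If $\eps^{(k)}\le\eps_*$ and $\eps_*$ is small, it follows that $n/t_k$ satisfies \eqref{eq:window} at level $k$ for every $n\in[n_k/2,8n_{k+1}]$.

Suppose that $\eps^{(0)},\dots,\eps^{(k)}\le\eps_*$. By \eqref{eq:rec1}, $\mathcal G_n$ decreases along the powers of two from $n_0$ to $n_k$. By \eqref{eq:match},
\[
 \eps^{(k+1)}\le C\eps^{(k)}\le C\mathcal G_{n_k}\le C\mathcal G_{n_0}\le C\eps^{(0)},
\]
with constants that do not depend on $k$. Choose $L_0$ and $\beta_0$ so that the right-hand side is at most $\eps_*$. Then the construction never stops, and \eqref{eq:rec1}--\eqref{eq:rec3} hold for all powers of two $n\ge n_0$.

From now on, constants may depend on $L$ or $\beta$.

\medskip\noindent\emph{Step 3: powers of two.}
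Let $n=2^j$. From \eqref{eq:rec1} we get first $\mathcal G_n=O(1/j)$, and then
\begin{equation}\label{eq:G}
 \mathcal G_n=\frac{1+O(j^{-\kappa})}{4j\log2}.
\end{equation}
So the right-hand sides of \eqref{eq:rec2} and \eqref{eq:rec3} equal $1/(4j)+O(j^{-1-\kappa})$. Summing, we find $a,D\in(0,\infty)$ such that
\begin{equation}\label{eq:CV}
 \mathcal C_n=a(\log n)^{1/4}\{1+O(j^{-\kappa})\},\qquad
 4\mathcal V_n=D(\log n)^{1/4}\{1+O(j^{-\kappa})\}.
\end{equation}
The definition of $\mathcal C_n$ telescopes. It shows that $\log\mu=\lim_j2^{-j}\log c_{2^j}$ exists and is finite, and that
\begin{equation}\label{eq:cdyadic}
 \log c_n-n\log\mu=\sum_{i\ge0}2^{-i-1}\log\mathcal C_{2^in}=\log a+\tfrac14\log\log n+O(j^{-\kappa}).
\end{equation}

\medskip\noindent\emph{Step 4: general lengths.}
Let $n\in[n_k,n_{k+1}]$, and work at level $k$. By \eqref{eq:match}, \eqref{eq:G} and \eqref{eq:CV}, $\eps$ is of order $1/\log n$, and
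\begin{equation}\label{eq:level}
 g=\frac{1+O((\log n)^{-\kappa})}{4\log n},\qquad
 \frac{4\sigma^2}t=D(\log n)^{1/4}\bigl\{1+O((\log n)^{-\kappa})\bigr\}.
\end{equation}
Write $n=Mt+s_-+s_+$ with $s_\pm\in[0,t)$, and use ends of durations $t+s_\pm$. Lemma~\ref{lem:edge}(i) gives $\bP_M(Y\ge1)\le C\eps M\le\eps^{1/2}$.

By \eqref{eq:decomp}, there are functions $\phi_\pm$, determined by the normalizing constants, such that
\[
 \log c_n-\frac nt\log\Lambda=\phi_-(s_-)+\phi_+(s_+)+O(\eps^{1/2}).
\]
The left-hand side does not depend on how $n$ is decomposed. Put $\phi(s)=\phi_+(s)-\phi_+(0)$. Comparing $(s_-,s_+)=(s,0)$ with $(0,s)$ gives $\phi_-(s)-\phi_-(0)=\phi(s)+O(\eps^{1/2})$. Comparing $(s,s)$ with $(0,2s\bmod t)$ then gives
\[
 2\phi(s)=\phi(2s\bmod t)+O(\eps^{1/2}).
\]
The function $\phi$ is bounded, because $\log c_n$ is locally bounded. Taking suprema shows that $\phi=O(\eps^{1/2})$. Thus $\log c_n$ is within $O(\eps^{1/2})$ of an affine function on $[n_k,n_{k+1}]$. Interpolating \eqref{eq:cdyadic} between consecutive powers of two proves the formula for $c_n$.

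By Lemma~\ref{lem:llt}(i) and (iv), $\bE_M|S_n|^2=4\sigma^2(M+O(1))$ and $\|S_n\|_8\le C\sigma\sqrt M$. By \eqref{eq:cond} and H\"older's inequality,
\[
 v_n=4\sigma^2M\{1+O(\eps^\kappa)\}.
\]
With \eqref{eq:level}, this proves the formula for $v_n$.

For two chains, \eqref{eq:bulk} gives $\bI[X]=\gamma M^2+O(\eps M)$. Lemmas~\ref{lem:edge} and~\ref{lem:overlap} give $\bI[\binom X2+XY]\le C\eps_1^2M^4$. Hence
\[
 \bI[X\ge1,\,Y=0]\big/\bP(Y=0)=\gamma M^2\{1+O(\eps^\kappa)\}.
\]
In models (a) and (c), the left-hand side is $\sigma^{-4}w_n$. In model (b), it is $2\sigma^{-4}$ times the part of the sum defining $w_n$ that runs over one parity class. The other class is obtained by giving the two left ends durations of opposite parity. In all three models,
\[
 w_n=4\pi^2g\,\sigma^4M^2\{1+O(\eps^\kappa)\}=\frac{\pi^2}4\,g\,v_n^2\{1+O(\eps^\kappa)\}.
\]
Together with \eqref{eq:level}, this proves Theorem~\ref{thm:two}.

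\medskip\noindent\emph{Step 5: the scaling limit.}
By \eqref{eq:cond}, the total variation distance between $\mathsf P_n$ and $\bP_M$ is at most $\eps^{1/2}$. So it suffices to work under $\bP_M$. As $n\to\infty$, we have $M\to\infty$ and $v_n\sim4\sigma^2M$.

If $k/M\to s>0$, Lemma~\ref{lem:llt}(i) shows that $\|T^k_{\theta/\sqrt M}-e^{-s|\theta|^2/2}\Pi_0\|\to0$. Multiplying such operators gives the convergence of the finite-dimensional distributions of the path observed at the cutting times and divided by $\sigma\sqrt M$. Lemma~\ref{lem:llt}(iv) and Kolmogorov's criterion give tightness of its linear interpolation. Finally, by (R2), the largest diameter of a piece has $L^8$ norm at most $C\sigma M^{1/8}=o(\sigma\sqrt M)$. So the full path has the same limit, which is standard Brownian motion. This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}
\bibitem{AOS} A.~Adhikari, I.~Okada and D.~Shiraishi. Graph distance and effective resistance of the random walk trace in four and five dimensions. arXiv:2608.23135, 2026.
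\bibitem{BBS1} R.~Bauerschmidt, D.~Brydges and G.~Slade. Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation group analysis. \emph{Comm. Math. Phys.} 337 (2015).
\bibitem{BBS2} R.~Bauerschmidt, D.~Brydges and G.~Slade. Critical two-point function of the 4-dimensional weakly self-avoiding walk. \emph{Comm. Math. Phys.} 338 (2015).
\bibitem{BSTW} R.~Bauerschmidt, G.~Slade, A.~Tomberg and B.~Wallace. Finite-order correlation length for four-dimensional weakly self-avoiding walk and $|\varphi|^4$ spins. \emph{Ann. Henri Poincar\'e} 18 (2017).
\bibitem{BLZ} E.~Br\'ezin, J.~C.~Le Guillou and J.~Zinn-Justin. Approach to scaling in renormalized perturbation theory. \emph{Phys. Rev. D} 8 (1973).
\bibitem{BI} D.~Brydges and J.~Imbrie. End-to-end distance from the Green's function for a hierarchical self-avoiding walk in four dimensions. \emph{Comm. Math. Phys.} 239 (2003).
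\bibitem{BS} D.~Brydges and T.~Spencer. Self-avoiding walk in 5 or more dimensions. \emph{Comm. Math. Phys.} 97 (1985).
\bibitem{Dup} B.~Duplantier. Polymer chains in four dimensions. \emph{Nuclear Phys. B} 275 (1986).
\bibitem{dG} P.-G.~de Gennes. \emph{Scaling Concepts in Polymer Physics}. Cornell University Press, 1979.
\bibitem{HS} T.~Hara and G.~Slade. Self-avoiding walk in five or more dimensions. I. The critical behaviour. \emph{Comm. Math. Phys.} 147 (1992).
\bibitem{IM} D.~Iagolnitzer and J.~Magnen. Polymers in a weak random potential in dimension four: rigorous renormalization group analysis. \emph{Comm. Math. Phys.} 162 (1994).
\bibitem{Kato} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1966.
\bibitem{Law92} G.~F.~Lawler. Escape probabilities for slowly recurrent sets. \emph{Probab. Theory Related Fields} 94 (1992).
\bibitem{Law95} G.~F.~Lawler. The logarithmic correction for loop-erased walk in four dimensions. \emph{J. Fourier Anal. Appl.}, Special Issue (1995).
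\bibitem{MS} N.~Madras and G.~Slade. \emph{The Self-Avoiding Walk}. Birkh\"auser, 1993.
\bibitem{Nag} S.~V.~Nagaev. Some limit theorems for stationary Markov chains. \emph{Theory Probab. Appl.} 2 (1957).
\bibitem{SW} D.~Shiraishi and S.~Watanabe. Graph distance and effective resistance of the four-dimensional random walk trace. arXiv:2602.17076, 2026.
\end{thebibliography}

\end{document}
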